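\documentclass[a4paper,12pt,oneside]{article}
\usepackage[utf8]{inputenc}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}

\numberwithin{equation}{section}
\newtheorem{theo}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{defin}[equation]{Definition}
\newtheorem{rem}[equation]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\Or}{\mathcal O}
\newcommand{\eps}{\varepsilon}

\title{\LARGE\textbf{A Transitive Analytic Flow on the Torus\\ which is not Ergodic}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct a trigonometric polynomial vector field on the two-torus which has a single zero, whose other orbits are all dense, and which is not ergodic for the Lebesgue measure. In fact, a Borel subset of a transversal meets almost every orbit exactly once. Hence Morse's conjecture on metric transitivity, in its measurable form, is false on the torus. The proof rests on the asymptotics, in doubly logarithmic coordinates, of circle maps with different exponents on the two sides of a singular point.
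\end{abstract}

\section{Introduction}
The relation between dense orbits and ergodicity has a long history in low dimensional dynamics, see \cite{AZ, Ding, Furstenberg, Herman, Keane2, KM, OR, Sataev}. In 1946 Morse \cite{Morse} conjectured that an analytic system with a dense orbit is metrically transitive. The conclusion has two readings. The weak one asks that every \emph{closed} invariant set have zero or full Lebesgue measure. In this form the conjecture is proved in \cite{Ding} for flows on the torus and in \cite{AZ} for flows on all closed orientable surfaces. The reading which is customary in ergodic theory asks the same of every \emph{measurable} invariant set. We then call the flow ergodic; no invariant area is assumed.

In the measurable form the conjecture fails in dimension three, by suspending the examples of \cite{Furstenberg}. On surfaces of higher genus, transitive non-ergodic flows arise from minimal interval exchanges with several invariant measures, see \cite{Keane2, Sataev}. The torus offers no such mechanism, because a minimal circle homeomorphism is uniquely ergodic. Moreover, for vector fields on the torus without zeros the conjecture is true. This follows from the theorem of Herman and Katok that a $\mathcal C^2$ circle diffeomorphism with irrational rotation number is ergodic, see \cite[Chapter VII]{Herman} and \cite[Section 12.7]{KH}. To our knowledge, the case of analytic vector fields on the torus with zeros has remained open. We show that one zero is enough to destroy ergodicity completely, see Theorem \ref{theo:flow}.

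\paragraph{Theorem A.} There is a vector field on $\T^2=\R^2/\Z^2$, whose components are trigonometric polynomials, with the following properties.
\begin{itemize}
\item[-] It has exactly one zero, and every other orbit is dense.
\item[-] A closed transversal contains a Borel set which meets every orbit at most once, and the orbits which meet it fill a set of full area.
\end{itemize}
In particular the flow is not ergodic, and it has no ergodic component of positive area.

\bigskip

The vector field belongs to an explicit family, given in Subsection \ref{sub:fields}. Similar analytic examples follow on every closed surface other than the sphere, the projective plane and the Klein bottle, which carry no transitive flows. See Corollary \ref{cor:surfaces}.

The return map of our flow is a circle homeomorphism with one singular point. Its exponent is $a>1$ on the left of this point and $1/b<1$ on the right. Theorem A is deduced from a general statement on monotone families of such maps, Theorem \ref{theo:circle}. Recall that a Borel set is a measurable fundamental domain of a circle homeomorphism if its iterates are pairwise disjoint and cover almost all the circle. The following is a special case.

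\paragraph{Theorem B.} For uncountably many $t$, the circle homeomorphism
$$
x\mapsto t+1-\left(1-\sqrt x\right)^3 \pmod 1,\qquad x\in[0,1],
$$
is minimal and has a measurable fundamental domain.

\bigskip

The closest earlier results concern $\mathcal C^1$ diffeomorphisms. A minimal non-ergodic one is constructed in \cite{OR}, and minimal ones with a measurable fundamental domain are constructed in \cite{KM}, for every irrational rotation number. Those maps are built by infinitely many modifications of the derivative. Our examples are analytic away from one point, and only one real parameter is adjusted. On the other hand, we do not prescribe the rotation number.

The argument starts from a parameter for which the singular point is periodic, attracting from the left and repelling from the right. When the parameter increases, the periodic orbit disappears and leaves a narrow gate. We consider the return map to this gate. In the coordinate $\log\log(1/x)$, the approach to the gate and the escape from it are translations by $\log a$ and $\log b$, up to summable errors. If these numbers are rationally independent, the singular orbit can be closed again near any prescribed point. The new return map is so distorted that one of its fundamental domains contains nearly all of a fundamental domain of the old one. By repeating this step, we make the singular orbit dense while losing very little of a wandering set.

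Several ingredients have precedents. Logarithmic coordinates in which a recursion becomes affine, up to a controlled error, are used for maps with two different exponents in \cite{KvS, PT}. The comparison of two arithmetic progressions in a doubly logarithmic chart of the parameter is the main tool of \cite{IKS}. Lemma \ref{lem:phase} is an analogue, for B\"ottcher coordinates, of the Lavaurs phase in parabolic bifurcations. The limit along periodic parameters is in the spirit of \cite{AK}. Zeros of the topological type used here are called fake saddles. The generic ones have transition maps with linear leading term, see \cite{Marin}, so we need a more degenerate one.

\paragraph{Standing notation.} We write $A=O(B)$ if $|A|\le C|B|$ for a uniform constant $C$, and $A\asymp B$ if $A/B$ lies between two uniform positive constants. The Lebesgue measure of $E\subset\R$ is denoted by $|E|$. A \emph{figure} is a finite, possibly empty, union of compact intervals.

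\section{Class of Maps and Vector Fields}
This section defines the families of circle maps, their semistable parameters, and the vector fields of Theorem A.

\subsection{The class of maps}
Let $g_t$, with $t$ in a compact interval, be strictly increasing functions on $[0,\delta]$ which vanish at $0$, are continuous in $(t,x)$ and are $\mathcal C^1$ for $x>0$. We say that $g_t$ has \emph{exponent} $\ell>0$ if, as $x\to0$ and uniformly in $t$,
\begin{equation}\label{eq:exponent}
\frac{x g_t'(x)}{g_t(x)}=\ell+O\left(|\log x|^{-1/2}\right).
\end{equation}
Integration gives
\begin{equation}\label{eq:exponent2}
\log g_t(x)=\ell\log x+O\left(|\log x|^{1/2}\right).
\end{equation}
Hence $g_t^{-1}$ has exponent $1/\ell$, and exponents multiply under composition. A continuous family of increasing $\mathcal C^2$ diffeomorphisms fixing $0$ has exponent $1$.

\begin{defin}\label{def:admissible}
Let $a,b>1$ with $\log a/\log b$ irrational. A family $f_t$, $t\in[0,1]$, of increasing homeomorphisms of $\R$ with $f_t(x+1)=f_t(x)+1$ is admissible if, for some continuous function $t\mapsto c_t$, the following conditions hold.
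\begin{enumerate}
\item $f_t(x)$ is continuous in $(t,x)$ and strictly increasing in $t$.
\item For $x\notin c_t+\Z$, the derivatives $f_t'(x)>0$ and $f_t''(x)$ exist and are continuous in $(t,x)$.
\item $f_t(c_t)-f_t(c_t-x)$ has exponent $a$, and $f_t(c_t+x)-f_t(c_t)$ has exponent $1/b$.
\item $f_0(c_0)=c_0$, and $f_0(x)>x$ for $x\notin c_0+\Z$.
\end{enumerate}
\end{defin}

\begin{rem}\label{rem:example}
The family in Theorem B is admissible, with $c_t=0$, $a=3$ and $b=2$. Condition 4 is the inequality $(1-\sqrt x)^3<1-x$ on $(0,1)$.
\end{rem}

\subsection{Semistable parameters}\label{sub:semistable}
Fix an admissible family. After conjugating each $f_t$ by a translation, we assume that $c_t=0$. Monotonicity in $t$ may be lost in this way. We only need the following consequence of it, which is invariant under conjugacy. For integers $q\ge1$ and $p$,
\begin{equation}\label{eq:monotone}
f_{t_*}^q-p\ge \mathrm{id}\quad\text{and}\quad t>t_*\quad\Longrightarrow\quad f_t^q-p>\mathrm{id}.
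\end{equation}
For $\gamma=(q,p)\in\Z^2$ put $\gamma_t=f_t^q-p$. This defines an action of $\Z^2$ on $\R$. We write
$$
\Gamma_tE=\bigcup_{\gamma\in\Z^2}\gamma_t(E),\qquad \Or_t=\Gamma_t\{0\}.
$$
A set $E$ is \emph{$t$-wandering} if $\gamma_t(E)\cap E=\emptyset$ for all $\gamma\ne0$. For fixed $\gamma$ and $t\to t_*$, the maps $\gamma_t$ converge to $\gamma_{t_*}$ uniformly. On compact sets disjoint from $\Or_{t_*}$ they converge in $\mathcal C^1$, and the limit has positive derivative.

\begin{defin}
A parameter $t_*\in[0,1)$ is semistable if there are coprime integers $q\ge1$ and $p$ such that $F_{t_*}:=f_{t_*}^q-p$ satisfies $F_{t_*}\ge\mathrm{id}$ and has $\Or_{t_*}$ as its set of fixed points.
\end{defin}

By condition 4, the parameter $0$ is semistable. Let $t_*$ be semistable. The singular point has least period $q$ on the circle, so $\Or_{t_*}$ is discrete. Let $d$ be its least positive element, and choose integers $q',p'$ with $f_{t_*}^{q'}(d)=p'$. For every $t$ we set
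$$
F_t=f_t^q-p,\qquad H_t=f_t^{q'}-p'.
$$

\begin{lem}\label{lem:tiling}
The vectors $(q,p)$ and $(q',p')$ form a basis of $\Z^2$. For $z\in(0,d)$, the interval $I=(z,F_{t_*}(z))$ is $t_*$-wandering, and $\Gamma_{t_*}I$ is the complement of $\Gamma_{t_*}\{0,z\}$. A compact $t_*$-wandering set is disjoint from $\Or_{t_*}$ and meets only finitely many of the intervals $\gamma_{t_*}(\overline I)$.
\end{lem}
\begin{proof}
The group $\Z^2$ acts on the ordered set $\Or_{t_*}\simeq\Z$ by shifts, and $(q',p')$ acts as the shift by $-1$. The kernel has rank one and contains the primitive vector $(q,p)$. This gives the first claim. The components of $\R\setminus\Or_{t_*}$ are the images of $(0,d)$ under the powers of $H_{t_*}$, and $F_{t_*}$ is conjugate on $(0,d)$ to a translation of $\R$. So the intervals $\gamma_{t_*}(\overline I)$ form a locally finite tiling of $\R\setminus\Or_{t_*}$. Finally, a wandering set contains no fixed point of $F_{t_*}$.
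\end{proof}

\subsection{The vector fields}\label{sub:fields}
Fix $0<\beta_1<\beta_2\le 1/10$ with $\beta_1/\beta_2$ irrational. For $y\neq 0$ let
$$
r^2=x^2+y^2,\qquad R=\frac1{2r^2},\qquad \Theta=\beta_1\arctan\frac{x}{y^2}-\beta_2\arctan\frac{x}{y^3}.
$$
The derivatives of $\Theta$ are rational:
$$
\Theta_x=\frac{\beta_1y^2}{x^2+y^4}-\frac{\beta_2y^3}{x^2+y^6},\qquad
y\Theta_y=-\frac{2\beta_1xy^2}{x^2+y^4}+\frac{3\beta_2xy^3}{x^2+y^6}.
$$
On $\R^2\setminus\{0\}$ define
$$
V=R_x-R\,\Theta_x,\qquad W=1-yR_y+R\,y\Theta_y,\qquad D=r^4(x^2+y^4)(x^2+y^6).
$$
Then $DV$ and $DW$ are polynomials vanishing at the origin. They have degree at most $8$ in $x$ and at most $14$ in $y$.

\begin{lem}\label{lem:W}
Away from the origin, $\frac12\left(1+\frac{y^2}{r^4}\right)\le W\le\frac32\left(1+\frac{y^2}{r^4}\right)$. Moreover, for $0<|x|\le1$ and $|y|\le2$,
$$
\frac{|\Theta_x|}{W}=O\left(|y|\,|x|^{-2/3}\right).
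$$
\end{lem}
\begin{proof}
We have $-yR_y=y^2/r^4$. If $|x|\ge1$, then $|Ry\Theta_y|\le\frac12(\beta_1+\frac32\beta_2)\le\frac18$. If $|x|\le1$, then $|x|r^2\le\frac32(x^2+y^4)$ and $|xy|r^2\le\frac32(x^2+y^6)$, so
$$
|Ry\Theta_y|\le\frac{y^2}{r^4}\left(\beta_1\frac{|x|r^2}{x^2+y^4}+\frac32\beta_2\frac{|xy|r^2}{x^2+y^6}\right)\le\frac38\,\frac{y^2}{r^4}.
$$
This proves the first claim. It implies $y^2/W\le\min\{r^2|y|,2r^4\}$, and therefore
$$
\frac{|\Theta_x|}{W}\le\min\{r^2|y|,2r^4\}\left(\frac1{x^2+y^4}+\frac{|y|}{x^2+y^6}\right).
$$
For $|y|\le|x|$ this is $O(|y|)$. For $|x|\le|y|$ use $r^4\le4y^4$, together with $x^2+y^4\ge|x|^{1/2}|y|^3$ and $x^2+y^6\ge|x|^{2/3}y^4$.
\end{proof}

Let $M\ge0$ be a constant, to be chosen later, and let $t\in[0,1]$. Put
\begin{align*}
P&=DW+x^{100}(1+y^2)^7,\\
Q_t&=yDV+x^{98}(1+y^2)^7\left(t(1+y^2)+My^2\right).
\end{align*}
The degrees have not been optimized. For $(u,v)\in\T^2$ substitute $x=\tan\pi u$ and $y=\tan\pi v$, and define
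\begin{equation}\label{eq:field}
X_t=\frac{P}{(1+x^2)^{50}(1+y^2)^7}\,\frac{\partial}{\partial u}+\frac{Q_t}{(1+x^2)^{49}(1+y^2)^8}\,\frac{\partial}{\partial v}.
\end{equation}
For $0\le j\le2k$ we have $x^j/(1+x^2)^k=\sin^j(\pi u)\cos^{2k-j}(\pi u)$. So both components are trigonometric polynomials. By Lemma \ref{lem:W}, the first one is at least
$$
\sin^{100}(\pi u)+\tfrac12\cos^{100}(\pi u)\sin^{14}(\pi v).
$$
Hence the origin is the only zero of $X_t$, and $u$ increases along all other orbits. The constants $t$ and $M$ appear only in the second component, through the term
\begin{equation}\label{eq:push}
\sin^{98}(\pi u)\left(t+M\sin^2(\pi v)\right).
\end{equation}
In the coordinates $(x,y)$, the orbits are the graphs of the solutions of
\begin{equation}\label{eq:ode}
\frac{dy}{dx}=\frac{Q_t}{P}=\Phi+\Pi_t,\qquad\text{where }\Phi=\frac{yV}{W}.
\end{equation}
The remainder $\Pi_t$ is $x^{98}$ times a polynomial, divided by $P\cdot DW$. Since $P\ge DW\ge x^8/2$, we get for $0<|x|\le1$, $|y|\le3$ and $0\le j\le3$
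\begin{equation}\label{eq:crude}
\partial_y^j\Phi=O\left(x^{-8(j+1)}\right),\qquad\partial_y^j\Pi_t=O\left(x^{98-16(j+1)}\right).
\end{equation}

\section{The asymptotics of the return maps}
We first show that the return maps of $X_t$ form an admissible family. We then describe an arbitrary admissible family just after a semistable parameter.

\subsection{Asymptotics of the passage near the zero}
In this subsection the constants may depend on $M$, but not on $t$.

\begin{prop}\label{prop:admissible}
The return map of $X_t$ to the circle $\Sigma=\{u=1/2\}$ is defined at all points but one, and it extends to a homeomorphism. For $M$ large, suitable lifts $f_t$ of these homeomorphisms form an admissible family with
$$
a=e^{\pi(\beta_2+\beta_1)},\qquad b=e^{\pi(\beta_2-\beta_1)}.
$$
\end{prop}

Two lemmas prepare the proof. The first one locates the separatrices.

\begin{lem}\label{lem:separatrix}
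For $\rho>0$ small, equation \eqref{eq:ode} has a unique solution $\phi_t$ on $0<|x|\le\rho$ with $|\phi_t(x)|\le x^{50}$. It depends continuously on $t$, and $\phi_0=0$.
\end{lem}
\begin{proof}
We have $\Phi(x,0)=0$ and $\partial_y\Phi(x,0)=-x^{-3}$. By \eqref{eq:crude}, in the horn $|y|\le x^{50}$,
$$
\Phi+\Pi_t=-x^{-3}y+O(x^{76}),\qquad\partial_y(\Phi+\Pi_t)=-x^{-3}+O(x^{26}).
$$
Consider one side of $x=0$, and take $\rho$ small. By the first formula, a solution which is in the horn stays in it while $|x|$ increases to $\rho$. So the vertical sections of the horn are carried to nested nonempty compact intervals at $|x|=\rho$. A point in their intersection gives $\phi_t$. By the second formula, the distance between two solutions in the horn grows as $|x|$ decreases to $0$. This forces uniqueness. A limit of solutions contained in the horn is contained in the horn, so uniqueness implies continuity in $t$. For $t=0$ the axis $y=0$ is invariant.
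\end{proof}

Set $\phi_t(0)=0$. Then $\phi_t$ is $\mathcal C^1$, because $\phi_t'=O(x^{47})$. We use the coordinate $\eta=y-\phi_t(x)$.

\begin{lem}\label{lem:passage}
Let $\rho$ be small. A solution with $\eta(-\rho)=\eta_0\ne0$ small enough is defined on $[-\rho,\rho]$, and it satisfies there
\begin{equation}\label{eq:eta}
0<|\eta(x)|=O\left(\big|\log|\eta_0|\big|^{-1/2}\right).
\end{equation}
The map $|\eta_0|\mapsto|\eta(\rho)|$ has exponent $e^{\pi(\beta_1-\sigma\beta_2)}$, where $\sigma=\pm1$ is the sign of $\eta_0$.
\end{lem}
\begin{proof}
In this proof $r,R,\Theta,V,W,D$ are evaluated at $(x,\eta)$. Let $s=\log|\eta|$. Equation \eqref{eq:ode} becomes $ds/dx=V/W+\omega$, where
$$
\omega=\int_0^1\Big(\partial_y(\Phi+\Pi_t)(x,\phi_t(x)+\theta\eta)-\partial_y\Phi(x,\theta\eta)\Big)\,d\theta
$$
for $x\ne0$, and $\omega=0$ for $x=0$. By \eqref{eq:crude}, both $\omega$ and $\partial_\eta\omega$ are $O(x^{18})$ for $|\eta|\le2$.

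Let $\mu=e^{-\Theta}W$ and $Z=e^{-\Theta}R$. Then $\mu=e^{-\Theta}-\partial_sZ$ and $\mu V/W=\partial_xZ$. Hence
$$
\partial_x\mu+\partial_s(\mu V/W)=-e^{-\Theta}\Theta_x.
$$
Writing $W=DW/D$ shows that $\partial_\eta\log\mu=O(x^{-8})$. Let $s(x)$ be the solution with $s(-\rho)=s_0$. By the variational equation and Lemma \ref{lem:W}, as long as $0<|\eta|\le2$,
\begin{equation}\label{eq:variation}
\frac{d}{dx}\log\left(\mu\,\frac{\partial s}{\partial s_0}\right)=-\frac{\Theta_x}{W}+\frac{\partial_s(\mu\omega)}{\mu}=O\left(|\eta|\,|x|^{-2/3}\right).
\end{equation}

Choose $\rho$ so small that the solution through $(0,\sigma)$ satisfies $1/2\le|\eta|\le2$ on $[-\rho,\rho]$. We call it the barrier, and consider the solutions which start between it and $\eta=0$. They are defined at least on $[-\rho,0)$. The function $|x|^{-2/3}$ is integrable and $\mu\asymp1$ at $x=-\rho$. So \eqref{eq:variation} gives $\mu\,\partial s/\partial s_0\asymp1$. Put $L=R-s$. Since $\Theta$ is bounded, Lemma \ref{lem:W} gives $-\partial_sL=1+\eta^2/r^4\asymp\mu$. Thus
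$$
-\frac{\partial}{\partial s_0}L(x,\eta(x))\asymp1.
$$
The function $L$ is bounded on the barrier. Integrating in $s_0$ from the barrier, we obtain
\begin{equation}\label{eq:L}
C^{-1}|s_0|-C\le L(x,\eta(x))\le C|s_0|+C.
\end{equation}
As $L\ge-s$, the upper bound keeps $\eta$ away from $0$ when $x\to0^-$. So all these solutions cross $x=0$ at regular points and continue up to $x=\rho$. The same argument now gives \eqref{eq:L} on all of $[-\rho,\rho]$. As $L\le\eta^{-2}$, the lower bound gives \eqref{eq:eta}. At $x=\rho$, \eqref{eq:L} shows that $s(\rho)\asymp s_0$ for large $|s_0|$.

Finally, insert \eqref{eq:eta} in \eqref{eq:variation} and integrate over $[-\rho,\rho]$. At $x=\pm\rho$ we have $W=1+O(\eta^2)$ and $\Theta=\pm\frac\pi2(\beta_1-\sigma\beta_2)+O(\eta^2)$. Therefore
$$
\frac{\partial s(\rho)}{\partial s_0}=\frac{\mu(-\rho,\eta_0)}{\mu(\rho,\eta(\rho))}\left(1+O\left(|s_0|^{-1/2}\right)\right)=e^{\pi(\beta_1-\sigma\beta_2)}+O\left(|s_0|^{-1/2}\right).
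$$
This is \eqref{eq:exponent}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:admissible}]
Cut the torus along $\Sigma$, obtaining the cylinder $|u|\le1/2$. The graph of $\phi_t$ extends to a curve across the cylinder, which consists of the zero and two separatrices. Let $c_t$ be its initial point. By Lemma \ref{lem:passage}, the orbits starting near $c_t$, on either side, cross the cylinder. They converge uniformly to this curve as the initial point tends to $c_t$. The remaining orbits are trapped between them, so they also cross. Thus the cylinder is foliated by graphs which depend continuously on the initial point and on $t$. We call them \emph{leaves}. They define a circle homeomorphism. We lift it continuously in $t$, with $c_0=0$ and $f_0(0)=0$.

Away from $c_t$ the map is analytic in $(t,v)$, with positive derivative in $v$. This is condition 2. Outside $|x|\le\rho$ the passage is given by analytic diffeomorphisms, so condition 3 follows from Lemma \ref{lem:passage}. The ratio $\log a/\log b$ is irrational because $\beta_1/\beta_2$ is.

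By \eqref{eq:push} and the comparison theorem for scalar differential equations, the passage across any vertical strip is nondecreasing in $t$ and in $M$. For leaves through the zero this follows by continuity. Across a strip not containing $u=0$, the passage is strictly increasing in $t$. This gives condition 1.

For condition 4 take $t=0$, so that the lines $v=0$ and $v=1$ are leaves. If $M=0$, condition 3 gives $\delta>0$ such that $f_0(v)>v$ on $(0,\delta]\cup[1-\delta,1)$. By monotonicity this remains true for all $M\ge0$. On the strip $1\le x\le2$ we have $dv/du\ge C^{-1}M\sin^2(\pi v)-C$, with $C$ independent of $M$. So, as $M\to\infty$, the passage across this strip tends to $1$ at every point of $(0,1)$. The passages before and after the strip are bounded below by those for $M=0$, which are homeomorphisms of $[0,1]$. Hence $f_0(\delta)>1-\delta$ for large $M$. Then $f_0(v)>v$ on $[\delta,1-\delta]$ as well.
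\end{proof}

\subsection{Asymptotics near a semistable parameter}
From now on $f_t$ is any admissible family and $t_*$ is a semistable parameter. We keep the normalization and the notation of Subsection \ref{sub:semistable}, and take $t\ge t_*$ close to $t_*$. The constants may depend on $t_*$. Define
$$
\eps=\eps(t)=F_t(0),\qquad\iota_t(x)=\eps-x,\qquad S_t=\iota_t\circ F_t^{-1}\circ\iota_t.
$$
Then $\eps(t_*)=0$, and $\eps(t)>0$ for $t>t_*$ by \eqref{eq:monotone}. The interval $[0,\eps]$ is the gate. The map $F_t$ describes how orbits leave it in forward time, and $S_t$ how they leave it in backward time.

The maps $f_t^{q-1}$ form a continuous family of $\mathcal C^2$ diffeomorphisms near $f_{t_*}(0)$. So $F_t(x)-\eps$ has exponent $1/b$, and $g_t(x)=\eps-F_t(-x)$ has exponent $a$. Moreover $S_t=\eps+g_t^{-1}$ for $x\ge0$. We can therefore treat both maps together. Let $(T_t,\lambda,I_T)$ stand for either
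$$
\big(F_t,\ \log b,\ (0,d)\big)\qquad\text{or}\qquad\big(S_t,\ \log a,\ (0,-H_{t_*}(0))\big).
$$
In both cases
\begin{equation}\label{eq:T}
T_t=\eps+k_t,\qquad\text{where $k_t$ has exponent }e^{-\lambda}<1.
\end{equation}
The map $T_{t_*}$ fixes the endpoints of $I_T$ and moves the points of $I_T$ to the right. Let
$$
w(x)=\log\log\frac1x.
$$

\begin{lem}\label{lem:loglog}
There is $\delta>0$ with the following property. If $x>0$ and $x,\dots,T_t^{n-1}(x)$ lie in $[\eps,\delta]$, then
\begin{equation}\label{eq:loglog}
w(T_t^n(x))=w(x)-n\lambda+O\left(e^{-w(T_t^n(x))/2}\right),
\end{equation}
and the derivative of $w\circ T_t^n\circ w^{-1}$ at $w(x)$ is $\asymp1$.
\end{lem}
\begin{proof}
For small $x\ge\eps$ we have $\eps/k_t(x)\le x/k_t(x)$. By \eqref{eq:exponent2} this is at most a positive power of $x$. So, on $[\eps,\delta]$, the map $T_t$ itself satisfies \eqref{eq:exponent} and \eqref{eq:exponent2} with $\ell=e^{-\lambda}$. Since $|\log x|=e^{w}$, the map $\widetilde T=w\circ T_t\circ w^{-1}$ satisfies
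$$
\widetilde T(w)=w-\lambda+O(e^{-w/2}),\qquad
\widetilde T'(w)=\frac{xT_t'(x)}{T_t(x)}\cdot\frac{\log x}{\log T_t(x)}=1+O(e^{-w/2}).
$$
For $\delta$ small, each step lowers $w$ by an amount between $\lambda/2$ and $2\lambda$. The errors along the orbit are then dominated by a geometric series, whose sum is of the order of its last term.
\end{proof}

Apply the lemma with $t=t_*$. It shows that the limit
$$
B_T(x)=\lim_{j\to\infty}\left(w(T_{t_*}^{-j}(x))-j\lambda\right),\qquad x\in I_T,
$$
exists. It also shows that, near $0$, $B_T$ is an increasing bi-Lipschitz function of $w$ with $B_T=w+O(e^{-w/2})$. Since $B_T\circ T_{t_*}=B_T-\lambda$, the map $B_T:I_T\to\R$ is a decreasing homeomorphism.

\begin{lem}\label{lem:phase}
Let $t_i>t_*$ tend to $t_*$, and let $\eps_i=\eps(t_i)$. Let $m_i$ be integers with $w(\eps_i)-m_i\lambda\to\sigma\in\R$. Then
$$
T_{t_i}^{m_i}(\eps_i)\to B_T^{-1}(\sigma).
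$$
Moreover, for large $i$, the maps $T_{t_i}^{m_i}$ are uniformly bi-Lipschitz from $[\eps_i,T_{t_i}(\eps_i)]$, with the coordinate $w$, to $\R$, with the usual coordinate.
\end{lem}
\begin{proof}
By \eqref{eq:loglog}, the orbit of $\eps_i$ leaves $[\eps_i,\delta]$ at time $m_i+O(1)$. So, for a fixed large $j$, Lemma \ref{lem:loglog} applies to $T_{t_i}^{m_i-j}$ on $[\eps_i,T_{t_i}(\eps_i)]$. The point $x_i=T_{t_i}^{m_i-j}(\eps_i)$ satisfies
$$
w(x_i)=\sigma+j\lambda+o(1)+O(e^{-j\lambda/2})\qquad\text{as }i\to\infty,
$$
and the same formula holds for $B_T(x_i)$. In particular the intervals $[x_i,T_{t_i}(x_i)]$ stay in a compact subset of $I_T$. On this set $T_{t_i}^j\to T_{t_*}^j$ in $\mathcal C^1$. This gives the bi-Lipschitz bound, and also
$$
\limsup_{i\to\infty}\left|B_T\left(T_{t_i}^{m_i}(\eps_i)\right)-\sigma\right|=O(e^{-j\lambda/2}).
$$
Now let $j\to\infty$.
\end{proof}

\subsection{The next semistable parameter}
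The following proposition is the inductive step of the construction.

\begin{prop}\label{prop:step}
Let $t_*$ be semistable, let $z\in(0,d)$ and let $I=(z,F_{t_*}(z))$. There are semistable parameters $t_i>t_*$, tending to $t_*$, such that
\begin{enumerate}
\item there are points $z_i\in\Or_{t_i}$ with $z_i\to z$,
\item every compact subset of $I$ is $t_i$-wandering for all large $i$.
\end{enumerate}
\end{prop}
\begin{proof}
\emph{Closing the singular orbit.} Let $\sigma=B_F(z)$ and $\sigma'=B_S(-H_{t_*}(z))$. Because $\log a/\log b$ is irrational, there are integers $m_i,l_i\to\infty$ such that
$$
\tau_i:=\sigma+m_i\log b=\sigma'+l_i\log a+o(1).
$$
The function $\tau(t)=w(\eps(t))$ is continuous for $t>t_*$ and tends to $+\infty$ as $t\to t_*$. Choose parameter intervals $J_i$, converging to $t_*$, with $\tau(J_i)=[\tau_i-1,\tau_i+1]$. On $J_i$ consider the continuous function
$$
\Delta_i(t)=\iota_tH_tF_t^{m_i}(\eps)-S_t^{l_i}(\eps).
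$$
Lemma \ref{lem:phase} holds along any sequence of parameters. Hence $\Delta_i(t)-\Delta(\tau(t)-\tau_i)\to0$ uniformly on $J_i$, where
$$
\Delta(\theta)=-H_{t_*}\left(B_F^{-1}(\sigma+\theta)\right)-B_S^{-1}(\sigma'+\theta).
$$
The function $\Delta$ is strictly increasing and $\Delta(0)=0$. So, for large $i$, $\Delta_i$ has a zero $t_i\in J_i$, and $\tau(t_i)-\tau_i\to0$. By Lemma \ref{lem:phase}, the points $z_i=F_{t_i}^{m_i}(\eps(t_i))\in\Or_{t_i}$ converge to $z$. This proves point 1.

\smallskip
\emph{The new return map.} We now take $t=t_i$ and drop the indices. Let
$$
G=HF^{m+l+1}.
$$
The equation $\Delta_i(t_i)=0$ says that $HF^{m+1}(0)=F^{-l}(0)$, that is, $G(0)=0$. Since $G$ commutes with $F$, also $G(\eps)=\eps$. Consider
$$
\Psi=S^{-(l-1)}\circ\iota H\circ F^m:[\eps,F(\eps)]\to[\eps,S(\eps)].
$$
This is a decreasing homeomorphism, and $\Psi(F(x))=S(\eps-G(x))$ for $x\in[0,\eps]$.

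The middle factor $\iota H$ acts on $[z_i,F(z_i)]$, which stays in a compact subset of $(0,d)$. The outer factors are controlled by Lemma \ref{lem:phase}. So $\Psi$ is bi-Lipschitz in the coordinate $w$, uniformly in $i$. On both its domain and its range, $|dw/d\log x|=1/|\log x|\asymp1/|\log\eps|$. Therefore $\Psi$ is also uniformly bi-Lipschitz in the coordinate $\log x$. Measuring distances to the two endpoints, we get for $x\in(0,\eps)$
\begin{equation}\label{eq:ends}
\log\frac{S(\eps)}{S(\eps-G(x))}\asymp\log\frac{F(x)}{\eps},\qquad
\log\frac{S(\eps-G(x))}{\eps}\asymp\log\frac{F(\eps)}{F(x)}.
\end{equation}

Let $T$ be $F$ or $S$. By \eqref{eq:T}, on $(0,\eps]$ we have $xT'(x)/T(x)\le1$ and $T(x)\ge\eps+K_ix$, where $K_i\to\infty$. Using the concavity of the logarithm, we get for $0<\xi\le\eps/2$
\begin{equation}\label{eq:gate}
\log\frac{T(\xi)}{\eps}\ge\frac{\xi}{\eps}\log(1+K_i),\qquad
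\log\frac{T(\eps)}{T(\eps-\xi)}\le\log\frac{\eps}{\eps-\xi}\le\frac{2\xi}{\eps}.
\end{equation}

\smallskip
\emph{Semistability.} Suppose that $G(x)\le x$ for some $x\in(0,\eps)$. If $x\le\eps/2$, then \eqref{eq:gate} and the first relation in \eqref{eq:ends} give
$$
\frac x\eps\log(1+K_i)\le\log\frac{F(x)}\eps\le C\log\frac{S(\eps)}{S(\eps-x)}\le2C\,\frac x\eps.
$$
If $x=\eps-\xi$ with $\xi\le\eps/2$, the second relation gives
$$
\frac\xi\eps\log(1+K_i)\le\log\frac{S(\xi)}\eps\le C\log\frac{F(\eps)}{F(\eps-\xi)}\le2C\,\frac\xi\eps.
$$
Both are impossible for large $i$. Hence $G>\mathrm{id}$ on $(0,\eps)$.

By \eqref{eq:monotone}, the intervals $F^j([0,\eps))$, $j\in\Z$, partition $\R$. As $G$ commutes with $F$, it follows that $G\ge\mathrm{id}$ and that its fixed points are the points $F^j(0)$. By Lemma \ref{lem:tiling}, the vectors corresponding to $F$ and $G$ form a basis of $\Z^2$. So these fixed points make up $\Or_{t_i}$, and the vector of $G$ is primitive. Its first entry is $q'+(m+l+1)q$, which is positive for large $i$. Thus $t_i$ is semistable.

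\smallskip
\emph{Wandering sets.} Let $Y\subset I$ be compact. For large $i$, it lies in $(z_i,F(z_i))$, at a distance from the endpoints which is bounded below. Let $x\in F^{-(m+1)}(Y)\subset(0,\eps)$. By Lemma \ref{lem:phase}, the $w$-distances from $F(x)$ to $\eps$ and to $F(\eps)$ are bounded below. So, for some $c>0$ depending on $Y$,
$$
\log\frac{F(\eps)}{F(x)}\ge c|\log\eps|,\qquad\log\frac{F(x)}\eps\ge c|\log\eps|.
$$
Compare these bounds with the second estimate in \eqref{eq:gate}, whose right hand side is at most $1$. For large $i$, the first bound forces $x<\eps/2$. The second one, together with the first relation in \eqref{eq:ends}, forces $G(x)>\eps/2$. Hence
$$
F^{-(m+1)}(Y)\subset\left(G^{-1}(\eps/2),\,\eps/2\right).
$$
The images of this interval under the powers of $G$ are pairwise disjoint and lie in $(0,\eps)$. So its images under all the maps $F^jG^k$ are pairwise disjoint. This proves point 2.
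\end{proof}

\begin{cor}\label{cor:persist}
In Proposition \ref{prop:step}, let $E$ be a compact $t_*$-wandering set disjoint from $\Gamma_{t_*}\{z\}$. Then $E$ is $t_i$-wandering for all large $i$.
\end{cor}
\begin{proof}
By Lemma \ref{lem:tiling}, $E$ is a finite union of compact sets $E^j\subset\gamma^j_{t_*}(I)$, with $\gamma^j\in\Z^2$. There is a compact $Y\subset I$ such that $E^j\subset\gamma^j_{t_i}(Y)$ for all $j$ and all large $i$. Once $Y$ is $t_i$-wandering, $\gamma_{t_i}(E^j)$ can meet $E^k$ only if $\gamma=\gamma^k-\gamma^j$. This leaves finitely many $\gamma\ne0$. For each of them, the compact sets $\gamma_{t_*}(E)$ and $E$ are disjoint, and they remain so for nearby parameters.
\end{proof}

\section{Statement and Proofs of the Main Theorems}
Corollary \ref{cor:persist} allows us to keep most of a wandering set. To reach full measure we also have to enlarge it.

\begin{lem}\label{lem:enlarge}
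Let $t_*$ be semistable, let $E$ be a $t_*$-wandering figure and let $\theta>0$. There are a $t_*$-wandering figure $E'\supset E$ and $\kappa>0$ such that
$$
\big|[0,1]\setminus\Gamma_tA\big|\le\theta
$$
for all $t$ in a neighborhood of $t_*$ and all Borel sets $A$ with $|E'\setminus A|\le\kappa$.
\end{lem}
\begin{proof}
Take $I$ as in Lemma \ref{lem:tiling}. By that lemma, $I\setminus\Gamma_{t_*}E$ is open. Exhaust it by an increasing sequence of figures $Y_j$. Each $E\cup Y_j$ is $t_*$-wandering, and the sets $\Gamma_{t_*}(E\cup Y_j)$ increase to a set with countable complement. So there are $E'=E\cup Y_j$ and $N$ such that, for $t=t_*$,
$$
\Big|[0,1]\setminus\bigcup_{|\gamma|\le N}\gamma_t(E')\Big|<\frac\theta2.
$$
The union consists of finitely many intervals whose endpoints move continuously. Hence the inequality persists for $t$ near $t_*$. As $E'$ is disjoint from $\Or_{t_*}$, these finitely many maps $\gamma_t$ have uniformly bounded derivatives on $E'$. For $\kappa$ small, removing measure $\kappa$ from $E'$ therefore removes at most $\theta/2$ from the union.
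\end{proof}

\begin{theo}\label{theo:circle}
Let $f_t$ be an admissible family. For uncountably many $t$, the circle homeomorphism induced by $f_t$ is minimal and has a measurable fundamental domain.
\end{theo}
\begin{proof}
Let $U_1,U_2,\dots$ be the nonempty open intervals with rational endpoints. We construct semistable parameters $t_k$, $t_k$-wandering figures $E_k$, numbers $\kappa_k>0$, and compact intervals $J_k$ with left endpoint $t_k$ and $0<|J_k|\le2^{-k}$. We start with $t_0=0$, $E_0=\emptyset$, $\kappa_0=1$ and $J_0=[0,1/2]$. For $k\ge1$ we require
\begin{equation}\label{eq:nested}
J_k\subset J_{k-1},\qquad\kappa_k\le\kappa_{k-1}/2,\qquad|E_{k-1}\setminus E_k|\le\kappa_{k-1}/2,
\end{equation}
and, for all $t\in J_k$,
\begin{enumerate}
\item $\Or_t$ meets $U_k$,
\item $\gamma_t(E_k)\cap E_k=\emptyset$ for $0<|\gamma|\le k$,
\item $|[0,1]\setminus\Gamma_tA|\le2^{-k}$ for all Borel sets $A$ with $|E_k\setminus A|\le\kappa_k$.
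\end{enumerate}

Assume that step $k-1$ is done, and let $t_*=t_{k-1}$. Choose $z\in(0,d)$ such that $\Gamma_{t_*}\{z\}$ meets $U_k$. By Lemma \ref{lem:tiling}, this orbit meets $E_{k-1}$ in a finite set. Remove from $E_{k-1}$ open intervals around these points, of total length at most $\kappa_{k-1}/2$. By Proposition \ref{prop:step} and Corollary \ref{cor:persist}, there is a semistable $t_k$ in the interior of $J_{k-1}$ such that the remaining figure is $t_k$-wandering and $\Or_{t_k}$ meets $U_k$. Enlarge this figure by Lemma \ref{lem:enlarge}, with $\theta=2^{-k}$. This gives $E_k$ and $\kappa_k$, which we may take at most $\kappa_{k-1}/2$. Properties 1--3 hold in a neighborhood of $t_k$, and we choose $J_k$ inside it.

Let $t$ be the point of $\bigcap_kJ_k$, and let
$$
E=\bigcup_{k}\bigcap_{j\ge k}E_j.
$$
Any two points of $E$ belong to $E_j$ for all large $j$. So $E$ is $t$-wandering, by property 2. By \eqref{eq:nested},
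$$
|E_k\setminus E|\le\sum_{j\ge k}|E_j\setminus E_{j+1}|\le\sum_{j\ge k}\frac{\kappa_j}2\le\kappa_k.
$$
Property 3 then shows that $\Gamma_tE$ has full measure. Hence the projection of $E$ to the circle, which is $\sigma$-compact, is a measurable fundamental domain.

By property 1, the orbit of $0$ is dense. For a circle homeomorphism with rational rotation number, every orbit has countable closure. So the rotation number of $f_t$ is irrational. A nontrivial fiber of Poincar\'e's semiconjugacy would be an interval met at most once by the dense orbit, which is impossible. Thus the map is conjugate to an irrational rotation, and it is minimal.

At each step there are infinitely many choices of $t_k$. Following two of them, with disjoint intervals $J_k$, we obtain uncountably many parameters.
\end{proof}

Theorem B follows by Remark \ref{rem:example}. We now return to the vector fields.

\begin{theo}\label{theo:flow}
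Let $M$ be large. For uncountably many $t$, the trigonometric polynomial vector field $X_t$ in \eqref{eq:field} has the following properties.
\begin{itemize}
\item[-] The origin is its only zero, and every other orbit is dense.
\item[-] There is a Borel set $E\subset\Sigma$ which meets every orbit at most once, and the orbits through $E$ fill a set of full area.
\item[-] Every invariant Borel set of positive area contains two disjoint invariant sets of positive area.
\end{itemize}
\end{theo}
\begin{proof}
By Proposition \ref{prop:admissible}, Theorem \ref{theo:circle} applies to the return maps. Take $t$ and a fundamental domain $E\subset\Sigma$ given by it.

The lifted coordinate $u$ increases strictly along nonconstant orbits. So a half-orbit either crosses $\Sigma$ infinitely often or tends to the zero. If both halves of a nonconstant orbit tended to the zero, the singular point of the return map would be periodic. Hence every nonconstant orbit contains a half-orbit of the return map. By minimality this is dense in $\Sigma$. The closure of the orbit then contains all orbits through $\Sigma$, so it is $\T^2$.

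The points where an orbit crosses $\Sigma$ lie in one orbit of the return map, so at most one of them is in $E$. The complement of the zero is covered by countably many flow boxes over arcs of $\Sigma$. Thus the orbits through a Borel subset of $\Sigma$ have zero area if and only if the subset has zero length. An orbit of the return map which avoids the singular point lies on a single orbit of the flow. So the flow orbit of almost every point of $\Sigma$ meets $E$, and the second property follows.

Finally, an invariant Borel set of positive area meets $E$ in a set of positive length. Split this set into two Borel parts of positive length, and take the orbits through each part.
\end{proof}

\begin{cor}\label{cor:surfaces}
Every closed connected surface other than the sphere, the projective plane and the Klein bottle carries an analytic flow which has a dense orbit, and for which some Borel set meets almost every orbit exactly once.
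\end{cor}
\begin{proof}
Let $X$ be given by Theorem \ref{theo:flow}. Extend the conjugacy between its return map and a rotation along the leaves. This gives a homeomorphism of $\T^2$ which takes the leaves to those of an irrational linear foliation. Choose points $(u_j,v_j)$, $1\le j\le k$, on distinct leaves, and let
$$
\chi=\prod_{j=1}^k\left(\sin^2\pi(u-u_j)+\sin^2\pi(v-v_j)\right).
$$
The fields $\chi X$ and $X$ have the same orbits outside finitely many leaves.

For the non-orientable surface of genus $g\ge3$, take $k=g-2$ and blow up these points. An analytic vector field vanishing at the centers lifts analytically to the blow-up. The lift of $\chi X$ has the required properties.

For the orientable surface of genus $g\ge2$, take $k=2g-2$ and a double cover branched at these points. By the analytic Morse lemma, $\chi=|\zeta|^2$ in a real analytic chart $\zeta\in\mathbb C$ around each of them. Give the cover the charts $z$ with $\zeta=z^2$. In them $\chi X$ lifts to $\frac12z\bar z^2X(z^2)$, which is analytic. The lifted foliation is homeomorphic to a linear foliation of a translation surface. It has no saddle connection, because the branch points lie on distinct non-closed leaves. By Keane's minimality theorem \cite{Keane1}, every nonsingular leaf of such a foliation is dense. All but finitely many lifted orbits project bijectively onto orbits of $X$. So the preimage of $E$ meets almost every orbit exactly once.
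\end{proof}

\end{document}
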